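\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Hull}{\operatorname{Hull}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\ol}[1]{\overline{#1}}

\title[Conjugacy in hyperbolic-by-cyclic groups]
{The conjugacy problem in cyclic extensions\\ of arbitrary hyperbolic groups}
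\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the suspension \(G\rtimes_\phi\Z\) of any hyperbolic group \(G\), by any automorphism \(\phi\), has solvable conjugacy problem. The group \(G\) may have torsion and any number of ends. One algorithm works for all pairs \((G,\phi)\); it also decides simultaneous conjugacy and computes centralisers. This extends Martino's theorem, which treats a fixed automorphism of a torsion-free one-ended group, and the free-by-cyclic theorem of Bogopolski, Martino, Maslakova and Ventura. It follows that in hyperbolic groups twisted conjugacy and Brinkmann's orbit problem are decidable, and fixed subgroups are computable.

The proof reduces conjugacy to two effective estimates in the Cayley graph of \(G\). We carry these estimates through invariant splittings over two-ended groups and through train track maps on splittings over finite groups. Accessibility and the canonical JSJ decomposition show that every pair is reached in finitely many steps.
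\end{abstract}

\maketitle

\section{Introduction}
\subsection{Statement and outline}

Every hyperbolic group has solvable conjugacy problem, but this property behaves badly under extensions. It fails for some free-by-free groups \cite{Miller}, and it can be lost in an overgroup of index two \cite{CollinsMiller}. For cyclic extensions, it is known to hold when the kernel is free \cite{BMMV}, when it is a surface group \cite{PreauxOr,PreauxNon}, and, by a recent theorem of Martino \cite{Martino}, when it is hyperbolic, torsion-free and one-ended. We show that hyperbolicity of the kernel is enough.

\begin{theorem}\label{thm:main}
There is an algorithm which takes as input a finite presentation of a hyperbolic group \(G\), an automorphism \(\phi\) of \(G\), and two finite tuples of elements of
\[
G_\phi=G\rtimes_\phi\langle t\rangle .
\]
It decides whether the tuples are simultaneously conjugate in \(G_\phi\), and computes a finite generating set for the centraliser of each. In particular, every hyperbolic-by-cyclic group has solvable conjugacy problem.
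\end{theorem}

Our actions are on the left. We write \(\ad_x(g)=xgx^{-1}\), so that \(\ad_t=\phi\) on \(G\). We put \(M=G_\phi\) and call it the \emph{suspension}. The \emph{height} \(\chi:M\to\Z\) is the homomorphism with kernel \(G\) and \(\chi(t)=1\).

\begin{corollary}\label{cor:twisted}
There are algorithms which, given a hyperbolic group \(G\), an automorphism \(\phi\) and elements \(u,v\in G\),
\begin{enumerate}[(i)]
\item decide whether \(g^{-1}u\phi(g)=v\) for some \(g\in G\);
\item compute a finite generating set for \(\Fix\phi\);
\item decide whether some \(\phi^n(u)\) is conjugate to \(v\), and whether some \(\phi^n(u)\) equals \(v\).
\end{enumerate}
\end{corollary}

For free groups these are theorems of Bogopolski--Martino--Maslakova--Ventura \cite{BMMV}, Bogopolski--Maslakova \cite{BM} and Brinkmann \cite{Brinkmann}, respectively. The first question in (iii) was raised for virtually free groups in \cite[Problem~4.3]{Carvalho}.

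\begin{corollary}\label{cor:extensions}
Let \(G\) be a hyperbolic normal subgroup of a group \(E\).
\begin{enumerate}[(i)]
\item If \(E/G\) is virtually cyclic, then \(E\) has solvable conjugacy problem.
\item If \(E/G\) is torsion-free hyperbolic, then \(E\) has solvable conjugacy problem if and only if one can decide whether two elements of \(G\) are conjugate in \(E\).
\end{enumerate}
\end{corollary}

We prove by induction that every pair \((G,\phi)\) satisfies two conditions, stated precisely in Definition~\ref{def:tame}.
\begin{enumerate}
\item[(O)] A conjugacy class is either periodic under \(\phi\), or its length tends to infinity at a computable rate.
\item[(D)] If the automorphism \(\ad_x\) moves \(q\in G\) a distance at most \(r\), then it moves every point of a geodesic \([1,q]\) a computably bounded distance.
\end{enumerate}
Both conditions survive passage to finite extensions, although the conjugacy problem itself does not. Condition (D) turns out to concern only the attracting and repelling fixed points in \(\partial G\). Thus both conditions can be verified one orbit at a time, and we need neither a flaring estimate nor relative hyperbolicity of \(M\).

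Several ideas come from earlier work. The division into an orbit problem and a twisted conjugacy problem is that of \cite{BMMV}. The finite graphs in Proposition~\ref{prop:reduction} go back to Goldstein and Turner \cite{GT}. For free groups, controlling such a graph by following the finitely many rays which leave it is the strategy of \cite{CohenLustig,BM}; see also \cite{FH}. For the boundary dynamics compare \cite{Cooper,LL}, and for the growth of long legal segments \cite{BFH}. Angles in locally infinite trees were applied to suspensions by Dahmani and Li \cite{DahmaniLi}. We suspend the JSJ tree as in \cite{DahmaniKrishna,Martino}, and our train track maps come from Lyman's extension \cite{Lyman} of the Bestvina--Handel theorem \cite{BH}. The main new points are the criterion for (D) in Proposition~\ref{prop:criterion}, the treatment of bounded orbits in Lemma~\ref{lem:compact}, and the use of chains to handle both kinds of splitting.

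Section~\ref{sec:tame} deduces the algorithm from (O) and (D). Section~\ref{sec:attracting} gives the criterion for (D) and settles the base cases. Section~\ref{sec:chains} introduces chains. Sections~\ref{sec:twoended} and~\ref{sec:finite} contain the two inductive steps, and Section~\ref{sec:verification} assembles the proof.

\subsection{Torsion, ends and uniformity}

Torsion, infinitely many ends and uniformity are the three matters left aside in \cite[\S1.2]{Martino}, where a separate treatment of all torsion-free hyperbolic groups is announced. The obstacle to allowing torsion suggested there is a Nielsen--Thurston theory for orbifolds. We avoid it through the order of the induction. The quadratically hanging vertex groups of a non-trivial JSJ splitting are virtually free, and we deal with virtually free groups first. We do not assume that \(G\) is residually finite or virtually torsion-free.

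\begin{remark}[Input convention]
The automorphism is given by the images of the generators, and elements are given by words. No hyperbolicity constant, splitting or train track is supplied. The algorithm finds what it needs by exhaustive search, so we obtain no useful bound on running time or on conjugator length. In particular we do not address \cite[Open problem~4.16]{BRS}.
\end{remark}

\section{Tame suspensions}\label{sec:tame}
\subsection{Effective coarse geometry}

Fix a finite symmetric generating set of \(G\), with word length \(|g|\), metric \(d\) and Gromov product \((p\cdot q)_b\). Write \(\ol G=G\cup\partial G\), and let \(\Lambda H\) be the limit set of a subgroup \(H\). For a finite tuple \(\bar u=(u_i)\) in \(G\), put
\[
\|\bar u\|=\min_{p\in G}\max_i|p^{-1}u_ip| .
\]
A \emph{constant} is a number computable from the data already fixed. The letter \(K\) denotes a constant which may change from line to line, and \emph{near} means within a constant distance. A sequence \((a_n)\) \emph{diverges effectively} if from \(r\) we can compute \(N\) such that \(a_n>r\) for all \(n\geq N\).

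We use the following standard facts; a general reference is \cite[III.H and III.\(\Gamma\)]{BridsonHaefliger}.
\begin{enumerate}[label=(F\arabic*)]
\item There is a procedure which halts exactly on the finite presentations of hyperbolic groups, and returns a hyperbolicity constant \cite{Papasoglu}. One can then solve the word and conjugacy problems and find orders of elements. An element \(c\) of infinite order lies in a unique maximal two-ended subgroup \(E(c)\), and one can compute coset representatives for \(\langle c\rangle\) in \(E(c)\).
\item From generators of a quasiconvex subgroup one can compute a quasiconvexity constant, a distortion bound and a presentation. Membership and intersections are computable \cite{Kapovich,KMW}. If two such subgroups \(H,H'\) have finite intersection, then \((h\cdot h')_1\leq K\) for all \(h\in H\), \(h'\in H'\).
\item Automorphisms are bi-Lipschitz. Up to constant error they therefore preserve geodesics, centres of triangles, and nearest-point projections to quasiconvex sets.
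\item Consider a broken geodesic with Gromov products at most \(K\) at its corners. If its pieces are longer than a suitable constant, then it is a quasi-geodesic, and the distance between two corners is at least the length of the path between them minus a constant for each piece.
\item The fixed subgroup of an automorphism is quasiconvex \cite{Neumann}. Here no computable constant is asserted.
\item \(\|\bar u\|\leq\max_{i,j}\{\|u_i\|,\|u_iu_j\|\}+K\), by \cite[Theorem~1.4]{BF}.
\end{enumerate}

\subsection{The two conditions}

A tuple \(\bar u\) in \(G\) is \emph{periodic} if it is centralised by an element of \(M\) of non-zero height. Equivalently, \(\phi^n(\bar u)\) is conjugate in \(G\) to \(\bar u\) for some \(n>0\). There are finitely many conjugacy classes of tuples of given length and bounded norm, so otherwise \(\|\phi^n(\bar u)\|\to\infty\). Elements of finite order are periodic, since they lie in finitely many conjugacy classes.

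For \(\psi\in\Aut(G)\), the \emph{state} of \(p\in G\) is \(p^{-1}\psi(p)\). Put
\[
S_r(\psi)=\{p\in G: d(p,\psi p)\leq r\}.
\]
Two points have the same state exactly when they lie in the same coset \((\Fix\psi)p\). Thus \(S_r(\psi)\) is a finite union of such cosets. For \(k\in\Z\) it is contained in \(S_{r'}(\psi^k)\), with \(r'\) computable.

\begin{definition}[Tame pairs]\label{def:tame}
Consider the following conditions on a pair \((G,\phi)\) and on an automorphism \(\psi\) of \(G\).
\begin{enumerate}
\item[\textup{(O)}] Given \(u\in G\), we can decide whether \(u\) is periodic. If it is not, then \(\|\phi^n(u)\|\), \(n\geq0\), diverges effectively, uniformly in \(u\).
\item[\textup{(D)}] Given \(r\), we can compute \(R\) such that every geodesic from \(1\) to a point of \(S_r(\psi)\) lies in \(S_R(\psi)\).
\end{enumerate}
The pair is \emph{tame} if it satisfies \textup{(O)} and if \(\ad_x|_G\) satisfies \textup{(D)} for every \(x\in M\), uniformly in \(x\).
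\end{definition}

Every implication below is effective: the algorithms in the conclusion are constructed from the data and algorithms in the hypothesis. Since \(\phi\) is bi-Lipschitz, divergence in (O) need only be checked along the multiples of some \(k>0\). Also, if \((G,\phi)\) is tame, then so is \((G,\ad_s)\) for every \(s\) of positive height.

\subsection{Consequences of the orbit condition}

\begin{lemma}\label{lem:tuples}
If \textup{(O)} holds, then it holds for finite tuples, and for \(\phi^{-1}\) as well as \(\phi\).
\end{lemma}

\begin{proof}
Suppose \(u\) is not periodic and \(\|\phi^{-n}(u)\|\leq r\), with \(n>0\). Then \(\phi^{-n}(u)\) is conjugate to one of the finitely many non-periodic \(v\) with \(|v|\leq r\). The inequality \(\|\phi^n(v)\|\leq|u|\) bounds \(n\).

For a tuple, test the elements \(u_i\) and \(u_iu_j\). If all are periodic, then \(\|\phi^n(\bar u)\|\) is bounded by (F6), so \(\bar u\) is periodic. If one is not, its norms diverge effectively and are at most \(2\|\phi^n(\bar u)\|\).
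\end{proof}

\begin{lemma}\label{lem:qc}
Let \(H\leq G\) be quasiconvex and normalised by an element \(s\) of positive height. If \((H,\ad_s)\) satisfies \textup{(O)}, then the conclusion of \textup{(O)} holds in \((G,\phi)\) for all tuples in \(H\).
\end{lemma}

\begin{proof}
If a tuple in \(H\) moves \(p\) by at most \(r\), it moves a projection of \(p\) to \(H\) by at most \(r+K\). So its norm in \(G\) computably bounds its norm in \(H\). Apply Lemma~\ref{lem:tuples} in \(H\).
\end{proof}

\begin{lemma}\label{lem:dichotomy}
Let \(P\leq M\) be finitely generated. Either \(P\cap G\) contains a non-periodic tuple, or \(P\) is centralised by an element of positive height. If \textup{(O)} holds, we can find such a tuple or element.
\end{lemma}

\begin{proof}
Suppose that every tuple in \(H=P\cap G\) is periodic. If \(P=H\) we are done, so let \(P=H\rtimes\langle x\rangle\). If \(H\) is finite, or is two-ended with infinite centre, then \(\Aut(H)\) is finite and a power of \(x\) is central in \(P\).

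Otherwise \(H\) is two-ended with finite centre, or contains a non-abelian free group. In either case some tuple \(\bar h\) in \(H\) has finite centraliser in \(G\). As \(\bar h\) is periodic, \(C=C_M(\bar h)\) is two-ended and contains an element \(z\) of positive height. For \(y\in P\), the tuple \((\bar h,y\bar hy^{-1})\) is periodic, so \(C\cap yCy^{-1}\) has finite index in both groups. Hence \(z\) and \(yzy^{-1}\) have a common non-trivial power, and the two exponents agree because the heights do. A power of \(z\) therefore commutes with all the generators of \(P\).

For the last assertion, run the two searches in parallel, using Lemma~\ref{lem:tuples}.
\end{proof}

\begin{lemma}[Two stable letters]\label{lem:letters}
Assume \textup{(O)}, and let \(s,s'\in M\) have the same positive height. We can decide whether \(s^n=s'^n\) for some \(n>0\). If not, then \(|s^ns'^{-n}|\) diverges effectively.
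\end{lemma}

\begin{proof}
Put \(g_n=s^ns'^{-n}\), and apply Lemma~\ref{lem:dichotomy} to \(\langle s,s'\rangle\). Suppose first that a tuple of words \(\bar w(s,s')\) lies in \(G\) and is not periodic. We have
\[
s^n\,\bar w(s,s')\,s^{-n}=\bar w(s,\,g_ns'g_n^{-1}).
\]
Thus \(g_n\neq1\) for \(n>0\). If \(|g_n|\leq r\), the right side lies in a computable finite set, and Lemma~\ref{lem:tuples} bounds \(n\).

Suppose instead that \(z\) has positive height and commutes with \(s\) and \(s'\). After replacing \(z\) by a power, we can write \(s^m=hz\) and \(s'^m=h'z\), with \(m>0\) and \(h,h'\in G\). Then \(g_{mn}=h^nh'^{-n}\). Passing to further powers, we reach one of two cases. Either \(h,h'\) lie in a common torsion-free cyclic group, and \(g_{mn}=(hh'^{-1})^n\). Or they generate infinite cyclic groups with trivial intersection, and \(|g_{mn}|\geq|h^n|+|h'^n|-K\). So \(g_m=1\), or \(|g_{mn}|\) diverges effectively. The identity \(g_{n+1}=\ad_s(g_n)g_1\) extends the divergence to the remaining indices.
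\end{proof}

\subsection{The abstract reduction}

\begin{proposition}\label{prop:reduction}
If \((G,\phi)\) is tame, then simultaneous conjugacy is decidable in \(M\), and centralisers of finite tuples are computable. The same holds with conjugators and centralisers restricted to \(G\).
\end{proposition}

\begin{proof}
Let \(\bar x,\bar y\) be tuples with \(\chi(x_i)=\chi(y_i)\), and put \(\psi_i=\ad_{x_i}\). For \(g\in G\),
\[
g^{-1}x_ig=y_i\quad\Longleftrightarrow\quad g^{-1}\psi_i(g)=y_ix_i^{-1}.
\]
Take \(r=\max|y_ix_i^{-1}|\), and compute \(R\) as in (D) for all the \(\psi_i\). Form the finite graph whose vertices are the tuples \((w_i)\) with \(|w_i|\leq R\). For each generator \(a\), draw an edge labelled \(a\) from \((w_i)\) to \((a^{-1}w_i\psi_i(a))\) whenever the latter is a vertex. A path starting at \((1,\dots,1)\) ends at the tuple of states of its label. By (D), a geodesic word for a conjugator labels such a path. So \(\bar x,\bar y\) are conjugate under \(G\) exactly when \((y_ix_i^{-1})\) can be reached from \((1,\dots,1)\). Similarly, the loops at \((1,\dots,1)\) give generators of \(C_G(\bar x)\).

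It remains to decide whether \(t^n\bar xt^{-n}\) is \(G\)-conjugate to \(\bar y\) for some \(n\). Apply Lemma~\ref{lem:dichotomy} to \(\langle\bar x\rangle\). If an element of height \(k>0\) centralises \(\bar x\), only \(0\leq n<k\) need be tested. The same tests with \(\bar y=\bar x\) find an element of least positive height in \(C_M(\bar x)\), and this generates \(C_M(\bar x)\) together with \(C_G(\bar x)\). Otherwise some tuple of words \(\bar w(\bar x)\) lies in \(G\) and is not periodic. Then \(C_M(\bar x)\leq G\), and the necessary condition \(\|\phi^n(\bar w(\bar x))\|\leq\max_j|w_j(\bar y)|\) bounds \(|n|\).
\end{proof}

\section{Attracting points and displacement}\label{sec:attracting}
\subsection{Attracting points and routes}

Let \(\psi\in\Aut(G)\) fix \(\xi\in\partial G\), and let \(\rho\) be a geodesic ray from \(1\) to \(\xi\). By (F3), \(\psi\rho(n)\) is near \(\rho(\tau(n))\), where \(\tau(n)=|\psi\rho(n)|\). We call \(\xi\) \emph{attracting} if \(\tau(n)-n\to+\infty\), and \emph{repelling} if it is attracting for \(\psi^{-1}\).

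\begin{lemma}\label{lem:dynamics}
A fixed point outside \(\Lambda\Fix\psi\) is attracting or repelling. An attracting point \(\xi\) has a neighbourhood in \(\ol G\), which we call a \emph{basin}, on which \(\psi^n\to\xi\) uniformly. For each \(k>0\), the point \(\xi\) is attracting for \(\psi^k\) and is not in \(\Lambda\Fix\psi^k\).
\end{lemma}

\begin{proof}
Each \(S_r(\psi)\) lies in a bounded neighbourhood of \(\Fix\psi\). So if \(\xi\notin\Lambda\Fix\psi\), then \(|\tau(n)-n|\to\infty\). Since \(\tau\) has bounded increments, the sign is eventually constant. If it is negative then \(\xi\) is repelling, because \(\psi^{-1}\rho(\tau(n))\) is near \(\rho(n)\).

Let \(\xi\) be attracting. Applying (F3) to the triangle \((1,q,\xi)\) shows that \((\psi q\cdot\xi)_1-(q\cdot\xi)_1\to+\infty\) as \(q\to\xi\), \(q\neq\xi\). This gives the basin and the statement about powers. A basin contains no element fixed by \(\psi^k\).
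\end{proof}

\begin{definition}[Routes]
A \emph{route} for \(\theta\in\Aut(G)\) is a computable sequence \((m_n)\) in \(G\), together with a constant \(K\), such that
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item \(d(\theta m_n,m_{n+1})\leq K\);
\item \(m_i\) is within \(K\) of every geodesic \([1,m_j]\), for \(i\leq j\);
\item \(d(m_n,m_{n+1})\) diverges effectively.
\end{enumerate}
\end{definition}

The points of a route lie near a geodesic ray from \(1\), in increasing order from a computable index onwards. The endpoint of this ray is the \emph{endpoint} of the route. It is fixed by \(\theta\). When constructing routes we freely discard finitely many initial terms.

\subsection{A criterion for the displacement condition}

\begin{proposition}\label{prop:criterion}
Let \(\psi\in\Aut(G)\). Suppose that we can recursively list
\begin{enumerate}[(a)]
\item some quasiconvex subgroups \(H\), each with an integer \(k\neq0\) such that \(\psi^k(H)=H\) and an algorithm for \textup{(D)} for \(\psi^k|_H\), and
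\item some routes for non-zero powers of \(\psi\).
\end{enumerate}
Suppose that every attracting or repelling point of \(\psi\) lies in the limit set of a listed subgroup or is the endpoint of a listed route. Then \(\psi\) satisfies \textup{(D)}.
\end{proposition}

\begin{proof}
Fix \(r\) and write \(S_r=S_r(\psi)\). For \(b\in G\), call \(z\) a \emph{barrier for \(b\)} if \(z\) lies on no geodesic from \(b\) to a point of \(S_r\).

\smallskip\noindent
\emph{Claim. We can list barriers for \(b\) so that every geodesic ray from \(b\) to a point outside \(\Lambda\Fix\psi\) contains a listed barrier.}

\smallskip
We derive three families of checkable inequalities which hold whenever \(z\in[b,q]\) with \(q\in S_r\), and we list every \(z\) which violates one of them. Constants may depend on \(b\), on \(r\), and on the subgroup or route concerned.

First, \(\psi z\) is near \([\psi b,\psi q]\), and hence near \([b,q]\). Therefore
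\[
(z\cdot\psi z)_b\geq\min\{d(b,z),d(b,\psi z)\}-K .
\]
This eventually fails along any ray whose endpoint is not fixed by \(\psi\).

Next let \((H,k)\) be listed, put \(\theta=\psi^k\), and let \(q'\) be a projection of \(q\) to \(H\). We have \(d(q,\theta q)\leq K\), so \(d(q',\theta q')\leq K\) by (F3). Condition (D) for \(\theta|_H\) bounds the displacement of \(\theta\) along an \(H\)-geodesic from \(1\) to \(q'\), and hence along \([1,q']\). By thinness of the quadrilateral \((b,1,q',q)\), the point \(z\) is within \(d(z,H)+K\) of \([1,q']\). So \(d(z,\theta z)\) is bounded by a computable function of \(d(z,H)\). This eventually fails along any ray to an attracting or repelling point in \(\Lambda H\).

Finally, let \((m_n)\) be a listed route for \(\theta=\psi^k\), with endpoint \(\xi\), and let \(c\) be a centre of the triangle \((1,q,\xi)\). The map \(\theta^2\) fixes \(1\) and \(\xi\) and moves \(q\) a constant distance, so \(d(c,\theta^2c)\leq K\). Unless \(|c|\) is already bounded by a constant, \(c\) is near some \([m_n,m_{n+1}]\) in the range where the \(m_i\) occur in order. Then \(\theta^2c\) is near \([m_{n+2},m_{n+3}]\) by (R1), and so \(d(m_{n+1},m_{n+2})\leq K\). By (R3) this bounds \(n\), and hence \(|c|\). We conclude that
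\[
(z\cdot m_j)_b\leq(q\cdot m_j)_b\leq K\qquad\text{for all }j .
\]
This eventually fails along any ray to \(\xi\). The claim now follows from Lemma~\ref{lem:dynamics}.

\smallskip
For \(R\geq r\), an \emph{exit} is a point outside \(S_R\) which is adjacent to the component of \(1\) in \(S_R\). The state of a point determines the states of its neighbours. So a finite search finds all states of exits, and one representative exit for each. Suppose that a geodesic from \(1\) to \(S_r\) leaves \(S_R\). Translating its first exit by an element of \(\Fix\psi\), we see that some representative exit lies on a geodesic with both ends in \(S_r\). It therefore suffices to find an \(R\) for which we can certify that this does not happen.

Call a geodesic segment through \(b\) \emph{\(n\)-admissible} if each of its two halves, read from \(b\), either has length at most \(n\) and ends in \(S_r\), or has length \(n\) and avoids the first \(n\) listed barriers for \(b\). Whether such a segment exists is decidable. If \(b\) lies on a geodesic with both ends in \(S_r\), then one exists for every \(n\), by truncation. Conversely, if one exists for every \(n\), a limit of these segments is a geodesic through \(b\). Its infinite halves contain no listed barrier, so both its ends lie in \(S_r\cup\Lambda\Fix\psi\).

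By (F5), all geodesics with ends in \(S_r\cup\Lambda\Fix\psi\) lie in a bounded neighbourhood of \(\Fix\psi\), and hence in a single \(S_R\). So there are \(R\) and \(n\) such that no representative exit lies on an \(n\)-admissible segment through it. We search for such a pair and return \(R\).
\end{proof}

\subsection{Finite outer monodromy and two further cases}

\begin{proposition}\label{prop:base}
The pair \((G,\phi)\) is tame in each of the following cases.
\begin{enumerate}[(i)]
\item The class of \(\phi\) has finite order in \(\Out(G)\).
\item The group \(M\) is hyperbolic.
\item There are a finite-index subgroup \(H\leq G\) and an element \(s\) of positive height normalising it, such that \((H,\ad_s)\) is tame.
\end{enumerate}
Moreover, inner automorphisms of \(G\) always satisfy \textup{(D)}.
\end{proposition}

\begin{proof}
Suppose \(\psi^k=\ad_g\) with \(g\in G\) and \(k>0\). Then \(d(p,\psi^kp)\leq d(p,gp)+|g|\), which is bounded along any ray whose endpoint is fixed by \(g\). So \(\psi\) has no attracting or repelling points, and Proposition~\ref{prop:criterion} applies with empty lists. This proves the last assertion. It also proves (i), where every element is periodic.

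In case (ii), an element \(u\in G\) of infinite order has \(C_M(u)\leq G\), so it is not periodic. For each \(v\in G\) with \(|v|\leq r\), we decide whether \(u\) and \(v\) are conjugate in \(M\). If so, we find a conjugator, whose height is uniquely determined. This gives (O). If \(\chi(x)\neq0\), then \(S_r(\ad_x)\) consists of the elements of height zero which conjugate \(x\) to some \(wx\) with \(w\in G\), \(|w|\leq r\). By (F1) in \(M\), this is a computable finite set, which gives (D).

In case (iii), let \(u\) have infinite order and choose \(k>0\) with \(u^k\in H\). If \(u^k\) is periodic, then the elements \(\phi^n(u)\) have bounded stable length, hence bounded norm, and \(u\) is periodic. Otherwise use Lemma~\ref{lem:qc} and \(\|\phi^n(u^k)\|\leq k\|\phi^n(u)\|\). Every \(x\in M\) has a positive power in \(\langle H,s\rangle\), so (D) follows from Proposition~\ref{prop:criterion} with the single subgroup \(H\).
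\end{proof}

\section{Chains of periodic pairs}\label{sec:chains}
\subsection{Peripheral families}

Write \(y\cdot H=yHy^{-1}\). A \emph{peripheral family} is an \(M\)-invariant set \(\cH\) of infinite quasiconvex subgroups of \(G\), forming finitely many \(G\)-conjugacy classes, such that each member is its own normaliser in \(G\) and distinct members have finite intersection. In this section we assume that the members can be listed, and that \((H,\ad_s)\) satisfies (O), uniformly, whenever \(H\in\cH\) and \(s\) is an element of positive height normalising \(H\).

A pair \((H,H')\) of members is \emph{periodic} if some element of non-zero height normalises both. Let \(\approx\) be the equivalence relation generated by periodic pairs. It is \(M\)-invariant.

\begin{definition}[Chains]
A \emph{chain} for \(y\in M\) is a sequence \((H_i,s_i)_{i\in\Z}\), with \(H_i\in\cH\) and \(s_i\in M\), such that
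\begin{enumerate}[(i)]
\item the \(s_i\) have a common positive height, and \(s_i\) normalises \(H_i\) and \(H_{i+1}\);
\item \(H_i\neq H_{i+1}\), and \(s_{i-1}^n\neq s_i^n\) for all \(n>0\);
\item for some \(l\geq1\), we have \(y\cdot H_i=H_{i+l}\) and \(ys_iy^{-1}=s_{i+l}\) for all \(i\).
\end{enumerate}
\end{definition}

A chain is determined by finitely many terms. By Lemma~\ref{lem:letters}, applied in the groups \(H_i\), the chains for \(y\) can be listed.

\begin{lemma}\label{lem:shorten}
Suppose \(H\approx y\cdot H\). Then there is \(H_0\approx H\) such that one of the following holds:
\begin{enumerate}[(i)]
\item \(y\) normalises \(H_0\);
\item \(y\) commutes with an element of positive height which normalises \(H_0\);
\item \(H_0\) is a term of a chain for \(y\).
\end{enumerate}
\end{lemma}

\begin{proof}
In the class of \(H\), choose a shortest sequence \(H_0,\dots,H_l=y\cdot H_0\) whose consecutive pairs are periodic. If \(l=0\), we have (i). Otherwise consecutive terms are distinct. Choose \(s_0,\dots,s_{l-1}\) of a common positive height normalising the consecutive pairs, and extend both sequences \(y\)-equivariantly. This is a chain unless \(s_{i-1}^n=s_i^n\) for some \(i\) and some \(n>0\). In that event \((H_{i-1},H_{i+1})\) is periodic. If \(l\geq2\), deleting the \(\langle y\rangle\)-orbit of the term \(H_i\) contradicts minimality. If \(l=1\), then \(y\) commutes with \(s_0^n\).
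\end{proof}

\subsection{Estimates along a chain}

\begin{proposition}\label{prop:chains}
\leavevmode
\begin{enumerate}[(i)]
\item There is a procedure for \textup{(O)} which is correct whenever it halts, and which halts on every \(u\in G\) such that \(H\approx u\cdot H\) for some \(H\in\cH\).
\item Let \(\chi(x)>0\) and \(\psi=\ad_x\). We can list routes for positive powers of \(\psi\) with the following property. Let \(\xi\) be an attracting point of \(\psi\) which is in the limit set of no member of \(\cH\). If some \(H\in\cH\) has \(H\approx x\cdot H\) and has \(\Lambda H\) inside a basin of \(\xi\), then a listed route ends at \(\xi\).
\end{enumerate}
\end{proposition}

\begin{proof}
Given a chain for \(y\), put
\[
w_{i,n}=s_{i-1}^ns_i^{-n},\qquad
W_n=w_{1,n}\cdots w_{l,n}=s_0^n\,y\,s_0^{-n}\,y^{-1}.
\]
The element \(w_{i,n}\) has height zero and normalises \(H_i\), so it belongs to \(H_i\). Its length diverges effectively with \(n\), by Lemma~\ref{lem:letters} and (F2).

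Let \(a\in G\) satisfy \(a\cdot H_0=H_l\), and consider a product of blocks \(W_na\), possibly with varying \(n\). Divide each block into the pieces \(w_{1,n},\dots,w_{l-1,n},w_{l,n}a\). Consecutive \(H_i\) have finite intersection, and \(w_{l,n}a\in aH_0\). Hence, by (F2), the Gromov products at all corners are at most a constant. So (F4) applies once all the indices \(n\) exceed a constant.

(i) Search for the three alternatives of Lemma~\ref{lem:shorten}, with \(y=u\). In the first, \(u\in H_0\) and Lemma~\ref{lem:qc} applies. In the second, \(u\) is periodic. In the third, \(\ad_{s_0}^n(u)=W_nu\). Taking \(a=u\) and applying (F4) to the powers of \(W_nu\), we find that its stable length is at least \(\sum_i|w_{i,n}|-K\) for all \(n\) beyond a constant. Stable length is a lower bound for the norm, so we have effective divergence.

(ii) We associate a route to each chain for \(x\). Replacing \(x\) and the \(s_i\) by powers, assume that they have the same height. Put \(m_n=x^ns_0^{-n}\) and \(a=xs_0^{-1}\); these lie in \(G\). Then
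\[
\ad_x(m_n)=m_{n+1}a^{-1},\qquad m_n^{-1}m_{n+1}=W_na,\qquad a\cdot H_0=H_l .
\]
The first equation is (R1). The others, with (F4), give (R2) and (R3).

Now return to the original \(x\), and let \(\xi\) and \(H\) be as in the statement. Let \(\Hull(H)\) be the union of the geodesic lines with ends in \(\Lambda H\). The hulls of the members of \(\cH\) are uniformly quasiconvex and form a locally finite family. By hypothesis,
\begin{equation}\label{eq:hull}
\Hull(x^n\cdot H)\longrightarrow\xi .
\end{equation}
We claim that \eqref{eq:hull} passes to any \(H'\) such that \((H,H')\) is periodic. The pairs \(x^n\cdot(H,H')\) lie in finitely many \(G\)-orbits, so the sets \(\Hull(x^n\cdot H')\) contain points converging to \(\xi\). The groups \(x^n\cdot H'\) are pairwise distinct, since otherwise \(\xi\) would be in the limit set of one of them. So their hulls leave every bounded set, and uniform quasiconvexity proves the claim.

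Thus \eqref{eq:hull} holds for the group \(H_0\) given by Lemma~\ref{lem:shorten}. This excludes the first alternative of that lemma. In the second, \(x\) commutes with some \(s\) of positive height normalising \(H_0\). Write \(x^j=hs^k\) with \(j>0\) and \(h\in G\). Then \(h\in\Fix\psi\) and \(x^{jn}\cdot H_0=h^n\cdot H_0\), so \(h^n\to\xi\), contrary to Lemma~\ref{lem:dynamics}. Hence \(H_0\) is the initial term of a chain. In the associated route, \(m_n\cdot H_0\) runs through a subsequence of the \(x^n\cdot H_0\), so \(m_n\to\xi\) by \eqref{eq:hull}.
\end{proof}

\section{Splittings over two-ended groups}\label{sec:twoended}
\subsection{Trees and the Cayley graph}

Let \(G\) act cocompactly and without inversions on a simplicial tree \(T\), with edge stabilisers all finite or all two-ended. Vertex stabilisers are then quasiconvex \cite[Proposition~1.2]{Bowditch}. Hence, given the quotient graph of groups, we can compute with vertices and geodesics of \(T\).

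Choose a vertex \(o\), and a finite subtree \(Y\) which contains \(o\), contains \(ao\) for every generator \(a\), and contains an edge from every orbit. For a cell (vertex or edge) \(\sigma\), put
\[
X_\sigma=\{g\in G:\sigma\subset gY\}.
\]
This is a non-empty finite union of cosets \(G_\sigma g\), and \(X_{g\sigma}=gX_\sigma\). These sets are uniformly quasiconvex and form a locally finite family. A map \(F:T\to T\) is \emph{\(\psi\)-equivariant} if \(F(gp)=\psi(g)F(p)\). Our maps always send vertices to vertices and edges to edge paths.
\begin{enumerate}[label=(T\arabic*)]
\item If \(\sigma\) lies in the convex hull of \(\sigma_1\cup\sigma_2\), then every path in the Cayley graph from \(X_{\sigma_1}\) to \(X_{\sigma_2}\) meets \(X_\sigma\).
\item If \(F\) is \(\psi\)-equivariant and \(\sigma'\subset F(\sigma)\), then every point of \(\psi(X_\sigma)\) is near \(X_{\sigma'}\). If also \(\psi(G_\sigma)=G_{\sigma'}\), the two sets are at Hausdorff distance at most \(K\).
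\end{enumerate}
Indeed, for a path \((g_i)\) the union of the subtrees \(g_iY\) is connected, which gives (T1). For (T2), note that finitely many translates of \(Y\) cover \(F(Y)\), and that there are finitely many orbits of cells.

\begin{lemma}\label{lem:ends}
Let \(F\) be a \(\psi\)-equivariant quasi-isometry of \(T\), with \(\psi(G_v)=G_{Fv}\) whenever \(G_v\) is infinite. Let \(\xi\) be attracting for \(\psi\), and let \(\rho\) be a geodesic ray from \(1\) to \(\xi\). Then one of the following holds.
\begin{enumerate}[(i)]
\item \(\xi\in\Lambda G_v\) for a vertex \(v\) fixed by \(F\).
\item \(\xi\) is in no \(\Lambda G_v\). There is an end \(\epsilon\) of \(T\), fixed by \(F\), such that \(\rho\) meets \(X_\sigma\) for every cell \(\sigma\) of \([o,\epsilon)\), and \(X_\sigma\to\xi\) as \(\sigma\to\epsilon\).
\end{enumerate}
\end{lemma}

\begin{proof}
If \(\xi\in\Lambda G_v\), then also \(\xi\in\Lambda G_{Fv}\). If \(Fv\neq v\), then (T1) gives \(\xi\in\Lambda G_e\) for an edge \(e\) between them. This is impossible if \(G_e\) is finite. If \(G_e\) is two-ended, then \(\psi\) preserves the stabiliser of \(\xi\) in \(G\), which is two-ended. So \(\psi^2\) fixes an element of infinite order in it, contrary to Lemma~\ref{lem:dynamics}.

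Otherwise \(\rho\) meets each \(X_v\) in a finite set. The path in \(T\) through the vertices \(\rho(n)o\) thus visits each vertex finitely often, and converges to an end \(\epsilon\). Since \(F(\rho(n)o)=\psi(\rho(n))Fo\) and \(\psi\rho\) stays near \(\rho\), we have \(F\epsilon=\epsilon\). By (T1), \(\rho\) meets the sets \(X_\sigma\). These leave every bounded set and are uniformly quasiconvex, so they converge to \(\xi\).
\end{proof}

Suppose that \(M\) acts on a \(G\)-invariant set of vertices, extending the action of \(G\). Since there are finitely many \(G\)-orbits, the stabiliser of such a vertex \(v\) is \(G_v\rtimes\langle s_v\rangle\), with \(\chi(s_v)>0\). We call \((G_v,\ad_{s_v})\) a \emph{first-return pair}. Up to conjugacy in \(G\), only finitely many stabilisers occur.

\subsection{Invariant splittings}

\begin{proposition}\label{prop:twoended}
Suppose that \(M\) acts without inversions on a tree \(T\), and that the action of \(G\) is cocompact with two-ended edge stabilisers. If all the first-return pairs are tame, then \((G,\phi)\) is tame.
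\end{proposition}

\begin{proof}
Choose \(N\) such that, for each edge \(e\), the \(N\)th powers in \(G_e\) generate an infinite cyclic group \(\langle c_e\rangle\). Then \(xc_ex^{-1}=c_{xe}^{\pm1}\) for \(x\in M\). Also \(|g^{-1}c_eg|\leq K\) for \(g\in X_e\), so
\begin{equation}\label{eq:pair}
\|(c_e,c_{e'})\|\leq 2\,d(X_e,X_{e'})+K .
\end{equation}
The groups \(E(c_e)\) form a peripheral family. Two-ended groups have finite outer automorphism groups, so Section~\ref{sec:chains} applies to it. If \(e,e'\) are adjacent, then \((c_e,c_{e'})\) lies in a vertex group, and Lemma~\ref{lem:qc} gives the conclusion of (O) for it. If this tuple is periodic, so is the pair \((E(c_e),E(c_{e'}))\).

\emph{Condition \textup{(O)}.} If \(u\) is elliptic, use Lemma~\ref{lem:qc}. Otherwise let \((e_i)\) be the edges of its axis, in order. If all the tuples \((c_{e_i},c_{e_{i+1}})\) are periodic, then \(E(c_{e_0})\approx u\cdot E(c_{e_0})\), and Proposition~\ref{prop:chains}(i) applies. So suppose that \((c_{e_0},c_{e_1})\) is not periodic. Put \(u_n=\phi^n(u)\) and suppose \(d(p,u_np)\leq r\). The segment \([po,u_n^2po]\) contains two consecutive fundamental domains of the axis of \(u_n\), and so contains a \(\langle u_n\rangle\)-translate of \(t^ne_0\cup t^ne_1\). By (T1) and \eqref{eq:pair},
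\[
\|\phi^n(c_{e_0},c_{e_1})\|\leq4r+K .
\]
This bounds \(n\) computably.

\emph{Condition \textup{(D)}.} We use Proposition~\ref{prop:criterion}. Elements of height zero are covered by Proposition~\ref{prop:base}, and the hypotheses are symmetric in \(\phi\) and \(\phi^{-1}\). So it suffices to account for the attracting points of \(\psi=\ad_x\) when \(\chi(x)>0\).

List the groups \(G_v\) with \(xv=v\), and the routes of Proposition~\ref{prop:chains}(ii). If \(x\) is hyperbolic on \(T\), number the edges \((e_i)\) of its axis in the direction of translation, and test the tuples \((c_{e_i},c_{e_{i+1}})\). If one of them, say \((c_{e_0},c_{e_1})\), is not periodic, we list one more route. Let \(m_n\) be a point of \(X_{x^ne_0}\) nearest to \(1\). Then (R1) follows from (T2) and (F3). For large \(i\) and \(j\geq i\), the edge \(x^ie_0\) lies between \(o\) and \(x^je_0\). So \([1,m_j]\) meets \(X_{x^ie_0}\) and therefore passes near \(m_i\), which is (R2). Finally, \([m_n,m_{n+1}]\) meets \(X_{x^ne_1}\), so (R3) follows from \eqref{eq:pair}.

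Let \(\xi\) be attracting, and apply Lemma~\ref{lem:ends} with \(F=x\). Case (i) is covered by a listed subgroup, so assume case (ii). If \(x\) were elliptic, it would fix a ray to \(\epsilon\). Then \(\psi^2\) would fix \(c_e\) for every edge of this ray, giving \(\xi\in\Lambda\Fix\psi^2\). So \(x\) is hyperbolic and \(\epsilon\) is an end of its axis. Some \(\langle x\rangle\)-translate \(e\) of \(e_0\) has \(\Lambda G_e\) inside a basin of \(\xi\). If all the tested tuples are periodic, Proposition~\ref{prop:chains}(ii) applies to \(H=E(c_e)\). Otherwise, since \(X_{x^ne}\to\xi\), the additional route ends at \(\xi\).
\end{proof}

\section{Splittings over finite groups}\label{sec:finite}
\subsection{Train track maps}

In this section \(T\) has finite edge stabilisers, and its edges have length one. Let \(V_\infty\) be the set of vertices with infinite stabiliser.

\begin{definition}\label{def:tt}
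Let \(f:T\to T\) be \(\phi\)-equivariant and map each edge linearly onto a non-trivial reduced edge path. We call \(f\) a \emph{train track map} if
\begin{enumerate}[(i)]
\item \(f\) permutes \(V_\infty\), and \(\phi(G_v)=G_{fv}\) for \(v\in V_\infty\);
\item either \(f\) is an automorphism of \(T\), or \(f\) is \emph{expanding}, meaning that each edge maps onto at least two edges and every iterate of \(f\) is injective on each edge.
\end{enumerate}
An edge path is \emph{legal} if every iterate of \(f\) is injective on it.
\end{definition}

By (i), \(M\) acts on \(V_\infty\), with \(t\) acting as \(f\), and the groups \(G_v\), \(v\in V_\infty\), form a peripheral family. We write \(v\approx w\) for \(G_v\approx G_w\). If \(x=gt^k\) with \(k>0\), then \(F=gf^k\) is a train track map for \(\ad_x\).

Each \(\phi^{-1}(G_v)\) is elliptic, so we can construct a \(\phi^{-1}\)-equivariant map \(T\to T\). It is a coarse inverse of \(f\). Thus \(F\) is a quasi-isometry, and we can compute an integer \(B\) such that
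\begin{equation}\label{eq:bcc}
F[p,q]\ \text{ lies in the \(B\)-neighbourhood of }\ [Fp,Fq]\qquad(p,q\in T\cup\partial T).
\end{equation}

\begin{lemma}\label{lem:decide}
It is decidable whether a given equivariant map is a train track map and, if so, whether a given edge path is legal.
\end{lemma}

\begin{proof}
Only the conditions on all iterates need comment. Let \(Df\) send an oriented edge to the first edge of its image. Call a pair of edges with a common origin \emph{illegal} if some \(Df^n\) identifies them. Every iterate of \(f\) is injective on each edge if and only if no path \(f(e)\) turns through an illegal pair. In that case, a reduced path is legal if and only if it turns through no illegal pair.

Let \(Q\) be the number of orbits of oriented edges, multiplied by the largest order of an edge stabiliser. By equivariance, each fibre of \(Df^n\) has at most \(Q\) elements. The partitions into fibres are \(G\)-invariant and become coarser as \(n\) grows. Once two consecutive partitions agree, so do all later ones. Hence they stabilise by \(n=Q^2\), and illegality is tested by this one iterate.
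\end{proof}

Call an infinite vertex group of a non-trivial splitting of \(G\) over finite groups a \emph{factor} of \(G\). Factors are hyperbolic. We use accessibility \cite{Dunwoody} in the following form:
\begin{equation}\label{eq:access}
\text{there is no infinite sequence \(G=G_0,G_1,\dots\) with each \(G_{i+1}\) a factor of \(G_i\).}
\end{equation}
One way to see this form is through the first \(\ell^2\)-Betti number \(\beta\). For a splitting of an infinite group over finite groups, the Mayer--Vietoris sequence gives \(\beta(G)=\sum_v(\beta(G_v)-1/|G_v|)+\sum_e1/|G_e|\). Root a maximal subtree of the quotient graph at the factor, and pair each other vertex with its edge towards the root. This shows that each step lowers \(\beta\) by at least \(1/(2N)\), where \(N\) bounds the orders of the finite subgroups of \(G\).

\begin{proposition}\label{prop:existence}
If \(G\) has infinitely many ends, then some positive power of \(\phi\) is represented by a train track map on a tree with no global fixed point.
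\end{proposition}

\begin{proof}
The splittings of \(G\) over finite groups with finite or one-ended vertex groups form a single deformation space, which is \(\phi\)-invariant. By \cite[Theorem~1]{Lyman}, which applies whenever the edge groups are finite, \(\phi\) is represented by a relative train track map \(f_0\) on a cocompact tree \(T_0\) in this space. We need the following standard properties of such a map; compare \cite[\S5]{BH}. There is a finite filtration of \(T_0\) by subgraphs invariant under \(G\) and \(f_0\). The transition matrix of each stratum is zero or irreducible. If it is irreducible with Perron--Frobenius eigenvalue greater than one, and \(e\) is an edge of that stratum, then no edge of the stratum cancels when \(f_0^n(e)\) is tightened.

Take the smallest term of the filtration which contains the minimal subtree \(T_{\min}\), and restrict to its component containing \(T_{\min}\). Since \(f_0(T_{\min})\supset T_{\min}\), this component is \(f_0\)-invariant and its top stratum is irreducible. Collapse the lower strata. We obtain a tree \(T\) with no global fixed point, and an induced map \(f\).

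If the eigenvalue exceeds one, a power of \(f\) is expanding. If it equals one, then \(f\) sends edges to edges and permutes their orbits. The inclusions \(\phi(G_e)\leq G_{fe}\) of finite groups are then equalities, as one sees by going round each cycle of orbits. So \(f\) is bijective on edges and is an automorphism.

It remains to check Definition~\ref{def:tt}(i). Suppose \(v\in V_\infty\) and \(gf^kv=v\) for some \(g\in G\) and \(k>0\). Then \(\theta=\ad_g\phi^k\) maps \(G_v\) into itself. Let \(G_v\) act on \(T\) through \(\theta^{-1}\); the stabiliser of \(v\) is \(\theta(G_v)\). If this action had no fixed point, \(G_v\) would have a factor isomorphic to itself, contrary to \eqref{eq:access}. So it has a fixed point, necessarily \(v\), and \(\theta(G_v)=G_v\). This proves (i) on the set \(V'\) of vertices in \(V_\infty\) whose \(G\)-orbit is periodic under \(f\). For any \(v\in V_\infty\), there are \(n\) and \(w\in V'\) with \(f^nv=f^nw\). Then \(\phi^n(G_v)\leq\phi^n(G_w)\), so \(v=w\).
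\end{proof}

\subsection{Orbits of bounded length}

Fix \(x\) of positive height, put \(\psi=\ad_x\), and let \(F\) be the corresponding train track map. The sets \(X_e\) now have uniformly bounded diameter. Put \(\Delta(e,e')=\diam(X_e\cup X_{e'})\). The \emph{angle} of a geodesic at an interior vertex is the value of \(\Delta\) on its two edges at that vertex. Angles at vertices outside \(V_\infty\) are bounded. There are finitely many \(G\)-orbits of segments with bounded length and bounded angles.

\begin{lemma}[Large angles persist]\label{lem:angles}
Let \(a_n,b_n\in V_\infty\cup\partial T\), and suppose that the angle of \([a_n,b_n]\) at \(v_n\) tends to infinity. Then for large \(n\) the vertex \(Fv_n\) is interior to \([Fa_n,Fb_n]\), and the angle there tends to infinity.
\end{lemma}

\begin{proof}
Let \(v\in V_\infty\) and let \(a\in V_\infty\cup\partial T\) be different from \(v\), so that \(Fa\neq Fv\). Let \(e\) be the first edge of \([v,a]\), and \(e^*\) the first edge of \([Fv,Fa]\). We claim that \(\psi(X_e)\) is near \(X_{e^*}\).

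We have \(e^*\subset F(e')\) for some edge \(e'\) of \([v,a]\). By (T2), \(\psi(X_{e'})\) is near \(X_{e^*}\subset X_{Fv}\), and hence near \(\psi(X_v)\). So \(X_{e'}\) is near \(X_v\). A short path between them meets \(X_e\), by (T1). Thus \(\Delta(e,e')\leq K\), which proves the claim.

Apply the claim to \(a_n\) and to \(b_n\). Since \(\psi\) is bi-Lipschitz, the value of \(\Delta\) on the two resulting edges at \(Fv_n\) tends to infinity. In particular these edges are eventually distinct.
\end{proof}

\begin{lemma}\label{lem:compact}
Let \(v_n,w_n\in V_\infty\), and let \(C\) be an integer. Suppose that for each \(j\geq0\) we have \(d_T(F^jv_n,F^jw_n)\leq C\) for all sufficiently large \(n\). Then \(v_n\approx w_n\) for infinitely many \(n\).
\end{lemma}

\begin{proof}
We use induction on \(C\), the case \(C=0\) being trivial. The hypothesis passes to subsequences.

Suppose first that the angles of the segments \([v_n,w_n]\) are unbounded. Along a subsequence, choose \(z_n\in V_\infty\) at which the angle tends to infinity. For each \(j\), Lemma~\ref{lem:angles} shows that \(F^jz_n\) is interior to \([F^jv_n,F^jw_n]\) for large \(n\). So both \((v_n,z_n)\) and \((z_n,w_n)\) satisfy the hypothesis with \(C-1\). Two applications of the inductive hypothesis give \(v_n\approx z_n\approx w_n\) along a subsequence.

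Suppose now that the angles are bounded. Along a subsequence, all the pairs are \(G\)-translates of a single pair \((v,w)\). Then \(d_T(F^jv,F^jw)\leq C\) for every \(j\), and it suffices to show that \(v\approx w\). This is clear if the pair is periodic. If not, the pairs \((F^nv,F^nw)\) lie in distinct \(G\)-orbits, so their segments have unbounded angles. They satisfy the hypothesis, so the first case gives \(F^nv\approx F^nw\) for some \(n\). Hence \(v\approx w\).
\end{proof}

\subsection{The inductive step}

When \(F\) is expanding, define a \emph{seed} to be a legal path \([a,b]\) of length \(2B+2\), with midpoint \(p\), such that \(b\) and \(Fa\) lie on \([p,Fp]\). Seeds can be listed.

\begin{lemma}\label{lem:seed}
A seed determines a route for \(\psi\). If \(\xi\) and \(\epsilon\) are as in Lemma~\ref{lem:ends}\textup{(ii)} and \(b\in[p,\epsilon)\), then this route ends at \(\xi\).
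\end{lemma}

\begin{proof}
Put \(\gamma_n=[F^np,F^{n+1}p]\). We claim that \(\gamma_n\) begins with the first \(B+2^n\) edges of \(F^n[p,b]\), and ends with the last \(B+2^n\) edges of \(F^{n+1}[a,p]\). This holds for \(n=0\). Applying \(F\) at least doubles the length of each of these legal paths, and by \eqref{eq:bcc} at most \(B\) edges are lost. This proves the claim.

Since each \(F^n[a,b]\) is reduced, the \(\gamma_n\) concatenate to a geodesic ray. Let \(e_n\) be the first edge of \(\gamma_n\), and choose \(m_n\in X_{e_n}\). As \(e_{n+1}\subset F(e_n)\), (T2) gives (R1). Property (T1) gives (R2), once \(e_i\) separates \(o\) from the later edges. Property (R3) holds because \(\gamma_n\) has length at least \(2^n\) and the map \(g\mapsto go\) is Lipschitz.

If \(b\in[p,\epsilon)\), the same induction shows that \([F^np,\epsilon)\) begins with \(e_n\) for every \(n\). So the ray ends at \(\epsilon\), and \(m_n\to\xi\).
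\end{proof}

\begin{proposition}\label{prop:finite}
Suppose that \(\phi\) and \(\phi^{-1}\) are represented by train track maps, possibly on different trees. If the first-return pairs at all vertices with infinite stabiliser in both trees are tame, then \((G,\phi)\) is tame.
\end{proposition}

\begin{proof}
Let \(f:T\to T\) represent \(\phi\).

\emph{Condition \textup{(O)}.} Here we take \(F=f\). Put \(u_n=\phi^n(u)\). Run the following in parallel: a search for a period of \(u\); the procedure of Proposition~\ref{prop:chains}(i); and, if \(f\) is expanding and \(u\) is hyperbolic on \(T\), a search for a legal path of length greater than \(2B\) in a fundamental domain \([z,u_nz]\) of the axis of some \(u_n\).

Suppose the last search finds a path of length \(c\). By \eqref{eq:bcc}, its image lies within \(B\) of the axis of \(u_{n+1}\), and within \(B\) of \([fz,u_{n+1}fz]\). After removing \(B\) edges from each end, it lies in their intersection, which is a fundamental domain. We obtain a legal path of length at least \(2c-2B\), so the excess over \(2B\) doubles at each step. Thus the translation length of \(u_{n+j}\) is at least \(2^j\). Translation length is at most \(K\) times the norm, so we have effective divergence.

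We show that one of the procedures halts. Let \(u\) be non-periodic. If it is elliptic, it fixes a vertex of \(V_\infty\), and Proposition~\ref{prop:chains}(i) applies. So let \(u\) be hyperbolic, with translation length \(\ell\). If the translation lengths of the \(u_n\) are unbounded, then \(f\) is expanding. A fundamental domain for \(u_n\) is covered by the \(f^n\)-images of \(\ell\) edges, and these images are legal. So the last search succeeds.

Suppose instead that the translation lengths are bounded by \(C\). Since \(\|u_n\|\to\infty\), the axis of \(u_n\) has a vertex \(v_n\) at which the angle tends to infinity. For fixed \(j\) and large \(n\), Lemma~\ref{lem:angles} puts \(f^jv_n\) on the axis of \(u_{n+j}\). Hence \(d_T(f^jv_n,f^j(u_nv_n))\leq C\). Lemma~\ref{lem:compact} gives \(v_n\approx u_nv_n\) for some \(n\). Then \(v=t^{-n}v_n\) satisfies \(v\approx uv\), and Proposition~\ref{prop:chains}(i) applies.

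\emph{Condition \textup{(D)}.} As in Proposition~\ref{prop:twoended}, it suffices to account for the attracting points of \(\psi=\ad_x\) with \(\chi(x)>0\); the second tree serves for negative heights. List the groups \(G_v\) with \(v\in V_\infty\) and \(xv=v\), the routes of Proposition~\ref{prop:chains}(ii), and the routes determined by seeds.

Let \(\xi\) be attracting. We may assume that case (ii) of Lemma~\ref{lem:ends} holds. Let \(\gamma=[o,\epsilon)\) have edges \(e_0,e_1,\dots\), and choose \(g_i\in\rho\cap X_{e_i}\). Since \(\xi\) is attracting,
\begin{equation}\label{eq:push}
\psi(g_i)\text{ is near a point of \(\rho\) beyond \(g_i\), whose distance from \(g_i\) tends to infinity.}
\end{equation}

\smallskip\noindent
\emph{Case 1: \(d_T(p,Fp)\) is bounded on \(\gamma\), say by \(C\).} Suppose the angles of \(\gamma\) were bounded. Then \(d(g_i,g_{i+1})\) would be bounded, so \(\psi(g_i)\) would be at bounded distance from some \(g_j\). As \(\psi(g_i)o\) is at bounded distance from \(F(e_i)\), the difference \(|i-j|\) would be bounded. This contradicts \eqref{eq:push}.

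So there are vertices \(v_n\to\epsilon\) on \(\gamma\) at which the angle tends to infinity. We may assume that all lie in \(V_\infty\). Fix \(j\). For large \(n\), Lemma~\ref{lem:angles} puts \(F^jv_n\) on \([F^jv_0,\epsilon)\), and hence on \(\gamma\). Therefore \(d_T(F^jv_n,F^j(xv_n))\leq C\). By Lemma~\ref{lem:compact}, \(v_n\approx xv_n\) for infinitely many \(n\). For large \(n\), the set \(\Lambda G_{v_n}\) lies in a basin of \(\xi\). Proposition~\ref{prop:chains}(ii) now gives a listed route ending at \(\xi\).

\smallskip\noindent
\emph{Case 2: \(d_T(p,Fp)\) is unbounded on \(\gamma\).} Then \(F\) is expanding. Let \(i\) be large and let \(e'\) be an edge of \(F(e_i)\). By (T2) and \eqref{eq:push}, a path avoiding \(X_{e_i}\) joins \(X_{e'}\) to \(X_{e_j}\) for some \(j>i\). By (T1), \(e'\) lies on the same side of \(e_i\) as \(\epsilon\). Consequently, for every vertex \(p\) far enough along \(\gamma\), the projection of \(Fp\) to \(\gamma\) is strictly beyond \(p\).

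Start with such a vertex \(p_0\), and let \(p_{n+1}\) be the projection of \(Fp_n\). If \(p_0\) is far enough along \(\gamma\), then \(d_T(Fp_n,p_{n+1})\leq B\) by \eqref{eq:bcc}. As \(F\) is Lipschitz, the distances \(d_T(p_n,p_{n+1})\) must be unbounded. On the other hand \([p_{n+1},p_{n+2}]\subset[Fp_n,Fp_{n+1}]\), so by induction
\[
[p_n,p_{n+1}]\subset F^n[p_0,p_1].
\]
The right side is a union of a fixed number of legal paths. Hence the segments \([p_n,p_{n+1}]\) contain arbitrarily long legal paths.

Take such a path, of length at least \(6B+2\). By \eqref{eq:bcc}, the ends of its image are within \(2B\) of \([p_{n+1},p_{n+2}]\). Let \([a,b]\) be a subpath of length \(2B+2\), oriented towards \(\epsilon\), at distance at least \(2B\) from both ends, and let \(p\) be its midpoint. Then \(F[a,b]\subset[p_{n+1},p_{n+2}]\). This image is also oriented towards \(\epsilon\), because \(Fb\) is within \(B\) of \([Fa,\epsilon)\). So \(a,p,b,Fa,Fp\) occur in this order on \(\gamma\), and \([a,b]\) is a seed. By Lemma~\ref{lem:seed}, its route ends at \(\xi\).

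Proposition~\ref{prop:criterion} now gives (D).
\end{proof}

\section{Verification for an arbitrary hyperbolic group}\label{sec:verification}
\subsection{Derivations}

We recall the structure of one-ended hyperbolic groups, with torsion allowed. See \cite{Bowditch} and \cite[\S3.3, Theorem~3.9 and \S4.1]{GL}.

\begin{theorem}[Bowditch, Guirardel--Levitt]\label{thm:JSJ}
A one-ended hyperbolic group \(G\) acts cocompactly on a tree \(T\), with two-ended edge stabilisers, such that \(T\) is invariant under all automorphisms of \(G\). Every vertex group \(G_v\) is of one of the following types:
\begin{enumerate}[(i)]
\item two-ended;
\item rigid, in which case the automorphisms of \(G\) fixing \(v\) induce a finite subgroup of \(\Out(G_v)\);
\item quadratically hanging, in which case \(G_v\) maps with finite kernel onto the fundamental group of a compact hyperbolic \(2\)-orbifold, which has non-empty boundary unless \(T\) is a point.
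\end{enumerate}
\end{theorem}

A group of type (iii) is virtually free if the orbifold has boundary. Otherwise it is virtually a closed surface group, since extensions of surface groups by finite groups split over a subgroup of finite index.

A \emph{derivation} of \((G,\phi)\) is a finite object, defined recursively. It consists of one of the following.
\begin{enumerate}[(1)]
\item An equation \(\phi^k=\ad_g\), with \(k>0\) and \(g\in G\).
\item A successful run of the hyperbolicity test (F1) on \(M\).
\item A subgroup \(H\) and an element \(s\) as in Proposition~\ref{prop:base}(iii), with a derivation of \((H,\ad_s)\).
\item An \(M\)-tree as in Proposition~\ref{prop:twoended}, with derivations of its first-return pairs.
\item Train track maps for \(\phi\) and \(\phi^{-1}\), with derivations of their first-return pairs at the vertices with infinite stabiliser.
\end{enumerate}
In (4) and (5) we take one pair for each \(G\)-orbit of vertices. By Propositions~\ref{prop:base}, \ref{prop:twoended} and~\ref{prop:finite}, a derivation effectively yields algorithms showing that \((G,\phi)\) is tame.

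\begin{lemma}\label{lem:enumerate}
The derivations of a given pair can be recursively enumerated.
\end{lemma}

\begin{proof}
It suffices to have a procedure which halts exactly on the correct candidates. This is clear for (1) and (2), and for (3) we use coset enumeration and (F2).

A tree is specified by a finite graph of finitely presented groups, together with mutually inverse homomorphisms between its fundamental group and \(G\). We confirm by (F1) that the vertex groups are hyperbolic. We confirm that each edge group is finite, or is hyperbolic with a specified infinite cyclic subgroup of finite index. Injectivity of the edge maps is then decidable. The assertions about homomorphisms amount to finitely many equalities of words, which can be confirmed by enumeration. After this we can compute in the tree.

An equivariant map is specified by the images of representatives of the vertex orbits, and finitely many checks show that it is well defined. In (4) we also exhibit its inverse, and check adjacency and the absence of inversions on the finite quotient. In (5) we use Lemma~\ref{lem:decide}. The first-return pairs are read off from the induced permutation of the vertex orbits, and their derivations are checked recursively.
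\end{proof}

\begin{theorem}\label{thm:tame}
For every hyperbolic group \(G\) and every \(\phi\in\Aut(G)\), the pair \((G,\phi)\) has a derivation.
\end{theorem}

\begin{proof}
Call \(G\) \emph{good} if this holds for all \(\phi\). Finite and two-ended groups are good, by (1).

Suppose \(G\) has infinitely many ends and all its factors are good. By Proposition~\ref{prop:existence}, there are train track maps for \(\phi^k\) and \(\phi^{-k}\), for a common \(k>0\), whose infinite vertex groups are factors. So \(G\) is good, by (5) followed by (3) with \(H=G\). Factors of virtually free groups are virtually free. Induction, which is justified by \eqref{eq:access}, therefore shows that all finitely generated virtually free groups are good.

Next let \(G\) be a closed orientable hyperbolic surface group. By the Dehn--Nielsen--Baer theorem and the Nielsen--Thurston classification, some positive power of \(\phi\) is inner, or fixes an essential simple closed curve, or is pseudo-Anosov. In the first case use (1). In the second, the power preserves the dual splitting, whose vertex groups are free, and we use (4) after subdividing. In the third, its suspension is hyperbolic by Thurston's theorem \cite{Thurston}, and we use (2). So \(G\) is good, by (3). Applying (3) to a characteristic subgroup of finite index shows that every virtually closed hyperbolic surface group is good.

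Now let \(G\) be one-ended, and let \(T\) be the tree of Theorem~\ref{thm:JSJ}. If \(T\) is a point, then \(\Out(G)\) is finite or \(G\) is virtually a closed surface group, and we are done. Otherwise \(M\) acts on \(T\), without inversions after subdivision. Each first-return pair has finite outer monodromy or has a virtually free underlying group. So (4) applies, and \(G\) is good.

A second induction using \eqref{eq:access} now shows that every hyperbolic group is good.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute a hyperbolicity constant for \(G\), find \(\phi^{-1}\) by search, and enumerate derivations of \((G,\phi)\) as in Lemma~\ref{lem:enumerate}. By Theorem~\ref{thm:tame}, one is found. It provides the algorithms for (O) and (D), and we apply Proposition~\ref{prop:reduction}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twisted}]
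We have \(g^{-1}u\phi(g)=v\) exactly when \(g^{-1}(ut)g=vt\), and \(\Fix\phi=C_G(t)\). So (i) and (ii) follow from Proposition~\ref{prop:reduction}. The first question in (iii) asks whether \(u\) and \(v\) are conjugate in \(M\). For the second, apply Lemma~\ref{lem:letters} with \(s=t\) and \(s'=utu^{-1}\), for which \(s^ns'^{-n}=\phi^n(u)u^{-1}\). Either the orbit of \(u\) is finite and can be listed, or we obtain a bound on the positive \(n\) with \(\phi^n(u)=v\). Repeat with \(\phi^{-1}\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:extensions}]
(i) Replacing \(G\) by a finite extension, we may assume that \(E/G\) is trivial, infinite cyclic or infinite dihedral. Only the last case needs proof. Let \(E^+\) be the preimage of the translations, and fix \(a\in E\setminus E^+\). Elements \(x,y\in E^+\) are conjugate in \(E\) exactly when \(x\) is conjugate in \(E^+\) to \(y\) or to \(aya^{-1}\), which Theorem~\ref{thm:main} decides. If \(x,y\) map to conjugate reflections, we may arrange that they map to the same one. Any conjugator then lies in the hyperbolic group \(\langle G,x\rangle\).

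(ii) By \cite[Theorem~3.1]{BMV}, the stated equivalence holds provided that \(G\) has solvable twisted conjugacy problem, that \(E/G\) has solvable conjugacy problem, and that each non-trivial cyclic subgroup of \(E/G\) has finite index in its centraliser, with computable coset representatives. These hypotheses follow from Corollary~\ref{cor:twisted}(i) and (F1).
\end{proof}

\end{document}
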